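\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
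\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}{\widetilde X}
\newcommand{\be}{\mathbf e}

\begin{document}

\title[Regularity and $a^*$-invariant of powers of general ideals]{Optimal bounds for the asymptotic regularity and $a^*$-invariant of powers of general ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\proj R$ be a smooth projective variety of dimension $l$ over a field of characteristic zero, and let $I\subseteq R$ be generated by $l+1+c$ general forms of degree $d$, where $c\ge 1$. We prove that $a^*(I^q)\le qd+\lfloor l/c\rfloor-1$ and $\reg(I^q)\le qd+\lfloor l/c\rfloor$ for $q\gg0$. A smooth base locus may be prescribed, and for every $l$ and $c$ there are examples attaining both bounds. This proves the Beheshti--Eisenbud conjecture on fibers of general projections. We show that the statement fails in every positive characteristic. As an application, the Eisenbud--Goto bound holds for smooth complex varieties up to an additive constant depending only on the dimension.
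\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Let $R$ be a standard graded algebra over a field $k$, with maximal homogeneous ideal $\m$, and let $X=\proj R\subseteq\PP^n$. For a homogeneous ideal $I\subseteq R$, the function $\reg(I^q)$ is eventually linear in $q$ \cite{CHT,Ko,TW}. When $I=(F_0,\dots,F_m)$ is generated in one degree $d$, the free constant of this function has a geometric meaning. Let $\cR$ be the Rees algebra of $I$, let $\bx\subseteq X\times\PP^m$ be the blowup of $X$ along $I$, and let $\pi:\bx\to X$ and $\phi:\bx\to\PP^m$ be the projections. Write $a^*(\phi)$ and $\reg(\phi)$ for the largest $a^*$-invariant and the largest regularity of the homogeneous localizations $\cR_{(\wp)}$, where $\wp$ runs over the image of $\phi$. Then
\begin{equation}\label{eq.formula}
a^*(I^q)=qd+a^*(\phi)\quad\text{and}\quad\reg(I^q)=qd+\reg(\phi)\qquad\text{for } q\gg0 .
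\end{equation}
For $\m$-primary ideals this goes back to Eisenbud and Harris \cite{EH}. In general, the first formula is the main theorem of H\`a \cite[Theorem 1.2]{Ha}. He conjectured the second, which was proved by Chardin \cite[Theorem 5.3]{Ch}, together with a version for ideals generated in several degrees.

The formulas (\ref{eq.formula}) do not say how large the constants are. The purpose of this paper is to find the best possible bound for them, in terms of $\dim X$ and $m$, when $X$ is smooth and the forms are general. The expected answer is given by a conjecture of Beheshti and Eisenbud \cite[Conjecture 1.3]{BE}. They stated it in characteristic zero, as a bound for the regularity of fibers of a general projection. We quote the algebraic form found in \cite[Conjecture 0.1]{EH} and \cite[Conjecture 1.4]{Ha}, which allows any infinite field.

\begin{conjecture}[Beheshti--Eisenbud]\label{conj}
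Assume that $k$ is infinite and that $R$ is a domain of dimension $l+1$ with an isolated singularity. Let $c\ge1$, and let $I$ be generated by $l+1+c$ general linear forms. Then $\m^{q+\lfloor l/c\rfloor}\subseteq I^q$ for $q\gg0$.
\end{conjecture}

In characteristic zero, the conjecture holds whenever the fibers of $\phi$ have length at most $l/c+1$. By work of Mather \cite{Ma}, this is so if $l\le 6c+7$, or if $l\le 6c+8$ and $c\le3$ (see \cite{BE2}); for $c=1$ this means $l\le14$. It is also so for curvilinear and, more generally, licci fibers \cite{BE}. For large $l$, however, the length of a fiber can be exponential in $\sqrt l$, as shown in \cite[Section 2]{BE} following Lazarsfeld. Ran \cite{Ran} gives an upper bound of order $2^{\sqrt l}$ for the length when $X$ has large codimension. Eisenbud and Harris pointed out that they knew no function of $l$ and $c$ at all that could take the place of $\lfloor l/c\rfloor$.

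Our main result proves Conjecture \ref{conj} in characteristic zero for all $l$ and $c$. It applies to forms of any degree, and $I$ need not be $\m$-primary.

\begin{theorem}[Theorem \ref{thm.main}]\label{intro.main}
Assume that $\operatorname{char}k=0$, that $R$ is a domain, and that $X$ is smooth of dimension $l\ge1$. Let $J\ne0$ be a homogeneous ideal, generated in degrees less than $d$, such that $\proj R/J$ is smooth or empty. Let $c\ge1$, and let $I$ be generated by $l+1+c$ general forms of degree $d$ in $J$. Then for $q\gg0$,
$$a^*(I^q)\le qd+\lfloor l/c\rfloor-1\quad\text{and}\quad\reg(I^q)\le qd+\lfloor l/c\rfloor .$$
For $J=R$ we obtain $\m^{qd+\lfloor l/c\rfloor}\subseteq I^q$ for $q\gg0$.
\end{theorem}

In terms of (\ref{eq.formula}), this says that $a^*(\phi)\le\lfloor l/c\rfloor-1$ and $\reg(\phi)\le\lfloor l/c\rfloor$. Our second result shows that these numbers cannot be lowered, and that the assumption on $k$ cannot be removed.

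\begin{theorem}[Examples \ref{ex.sharp} and \ref{ex.charp}]\label{intro.sharp}
Let $l,c\ge1$, $d=1$ and $J=R$.
\begin{enumerate}
\item If $\operatorname{char}k=0$, there is a ring $R$ for which both inequalities of Theorem \ref{intro.main} are equalities.
\item If $k$ is infinite of positive characteristic and $l\ge2c$, then Conjecture \ref{conj} is false. It remains false if $\lfloor l/c\rfloor$ is replaced by any number depending only on $l$, $c$ and $k$.
\end{enumerate}
\end{theorem}

The case $c=1$ of Conjecture \ref{conj} is asserted, without restriction on the characteristic, in Theorem 1.5 of the preprint version of \cite{Ha}. The argument there identifies $\phi_*\cO_{\bx}$ with the structure sheaf of the image, which is not valid at multiple points, and part (2) contradicts the assertion. We do not decide Conjecture \ref{conj} in positive characteristic in the range $c\le l<2c$.

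Theorem \ref{intro.main} is deduced from a statement about the scheme-theoretic fibers of $\phi$. For a point $x$ of a finite scheme $Z$, let $s_x$ be the largest $s$ such that the $s$-th power of the maximal ideal of $\cO_{Z,x}$ is nonzero.

\begin{theorem}[Theorem \ref{thm.fiber} and Corollary \ref{cor.fiber}]\label{intro.fiber}
In characteristic zero, let $Z$ be a geometric fiber of a general linear projection to $\PP^{l+c}$ of a smooth projective variety of dimension $l$, where $l,c\ge1$. Then
$$\sum_{x\in Z}\big(c+(c+1)s_x\big)\le l+c .$$
In particular, the ideal sheaf of $Z$ has regularity at most $l/c+1$.
\end{theorem}

Beheshti and Eisenbud observed that their conjecture, combined with the method of Lazarsfeld \cite{La} and Kwak \cite{Kw}, would give the bound predicted by Eisenbud and Goto \cite{EG} for smooth varieties, up to a constant depending on $l$ and $n$. We carry this out with a constant depending on $l$ alone.

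\begin{theorem}[Theorem \ref{thm.EG}]\label{intro.EG}
Let $X\subsetneq\PP^n$ be a smooth nondegenerate variety of dimension $l\ge1$ over an algebraically closed field of characteristic zero. Then its ideal sheaf satisfies
$$\reg(\cI_X)\le\deg X-\codim X+1+\sum_{j=3}^{l}(j-2)\binom{l+j-1}{j}.$$
\end{theorem}

Bounds of this shape were known in small dimensions \cite{La,Kw}. In the bounds of \cite{BEL,KP}, which hold in every dimension, the degree is multiplied by a factor depending on the dimension or the codimension.

Our method starts from a principle of Mather \cite{Ma}, in the form given to it by Beheshti and Eisenbud \cite[Theorem 3.1]{BE2}: a quotient of the normal module $\cO_Z^{l+c}$ in which all deformations coming from the projection vanish has length at most $l+c$. In \cite{BE2} such quotients are obtained from subschemes of $Z$, and the moduli of those subschemes weaken the estimate. The new step is to construct a quotient of length at least $c+(c+1)s_x$ at an arbitrary point $x\in Z$. Skoda's theorem on multiplier ideals provides a divisorial valuation that detects $s_x$. In the spirit of \cite{ELM}, we replace this valuation by an arc. We then use, in place of a subscheme, an algebra recording the values and first derivatives of functions along the arc. The deformations of this algebra can be counted by linear algebra over a discrete valuation ring.

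The local construction occupies Section \ref{sec.local}. In Section \ref{sec.fiber} we apply it to general projections. Section \ref{sec.powers} contains the results on powers of ideals, the examples, and the application to smooth varieties.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Socle degrees and arcs}\label{sec.local}

The aim of this section is Proposition \ref{prop.local}, which attaches to an ideal of large socle degree a module of large length.

\begin{defn}
The {\it socle degree} of an Artinian local ring with maximal ideal $\n$ is the largest $s\ge0$ such that $\n^s\ne0$.
\end{defn}

Throughout the section, $k\subseteq K$ are fields of characteristic zero, with $K$ algebraically closed, and $Y$ is a smooth $k$-scheme of pure dimension $l\ge1$. We fix a closed point $x$ of $Y_K$, with local ring $(A,\n)$. We also fix $c\ge1$, set $m=l+c$, and let
$$f=(f_1,\dots,f_m)\in A^m$$
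be a vector whose entries generate an $\n$-primary ideal $\fa$. Let $s$ be the socle degree of $A/\fa$.

Choose \'etale coordinates $z_1,\dots,z_l$, defined over $k$, on an open subset of $Y$ containing the image of $x$. The elements $z_b-z_b(x)$ generate $\n$. Let $D_b=\partial/\partial z_b$ be the corresponding $K$-linear derivations of $A$. A derivation $\partial\in\Der_k(K)$ acts on $\cO_{Y_K}$ through the scalars. The induced derivation of $A$, also denoted by $\partial$, kills every $z_b$ and commutes with every $D_b$. It need not preserve $\n$.

Let $\Lambda=K[[\tau]]$. By an {\it arc} we mean a local $K$-algebra homomorphism $\gamma:A\to\Lambda$. If $\Delta$ is a derivation of $\Lambda$ whose restriction to $K$ is $\partial\in\Der_k(K)$, then
\begin{equation}\label{eq.chain}
\Delta(\gamma g)=\gamma(\partial g)+\sum_{b=1}^l\Delta(\gamma z_b)\,\gamma(D_bg)\qquad\text{for all } g\in A .
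\end{equation}
Indeed, $g\mapsto\Delta(\gamma g)-\gamma(\partial g)$ is a derivation $A\to\Lambda$ vanishing on $K$, and the $dz_b$ form a basis of $\Omega_{A/K}$.

We shall use Skoda's theorem in the following form \cite[Theorem 9.6.21]{PAG}. View $\fa$ as an ideal sheaf cosupported at $x$, and take a log resolution $Y'\to Y_K$ of it. For a prime divisor $E\subseteq Y'$, let $\kappa_E$ be its coefficient in the relative canonical divisor. Then the multiplier ideal of $\fa^l$ lies in $\fa$; that is,
\begin{equation}\label{eq.skoda}
\{g\in A \mid \ord_E(g)+\kappa_E\ge l\ord_E(\fa)\text{ for all $E$ lying over $x$}\}\subseteq\fa .
\end{equation}

\begin{lemma}\label{lem.arc}
After renumbering the $z_b$, there are an arc $\gamma$ and integers $\alpha\ge e\ge1$ with the following properties.
\begin{enumerate}
\item $\gamma(z_1-z_1(x))=\tau^e$, $\gamma(\n)\subseteq\tau^e\Lambda$ and $\gamma(\fa)\subseteq\tau^\alpha\Lambda$.
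\item Let $G=(\Lambda/\tau^{\alpha-e}\Lambda)^{l-1}$, let $W\subseteq G$ be the submodule generated by the vectors
$$w_j=\big(\gamma(D_2f_j),\dots,\gamma(D_lf_j)\big),\qquad 1\le j\le m,$$
and let $M=G/W$. Then $\alpha+\dim_KM\ge(s+1)e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $g\in\n^s\setminus\fa$. By (\ref{eq.skoda}), some divisor $E$ over $x$ satisfies $\ord_E(g)+\kappa_E<l\ord_E(\fa)$. Set $e=\ord_E(\n)$, $\alpha=\ord_E(\fa)$ and $\kappa=\kappa_E$. Then $\alpha\ge e\ge1$ and
\begin{equation}\label{eq.valuation}
se+\kappa+1\le l\alpha .
\end{equation}
Renumber the coordinates so that $\ord_E(z_1-z_1(x))=e$. At a general closed point of $E$, a local equation $u$ of $E$ is part of a regular system of parameters of $Y'$, and $z_1-z_1(x)$ is a unit times $u^e$. Sending $u$ to $\tau$ and the other parameters to $0$ defines an arc $\gamma$. It satisfies $\ord_\tau\gamma(h)\ge\ord_E(h)$ for all $h\in A$, with equality for $h=z_1-z_1(x)$. Units of $\Lambda$ have $e$-th roots, so (1) holds after a change of the parameter $\tau$.

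To prove (2), let $\tau^{\delta_1},\dots,\tau^{\delta_{l-1}}$, with $\delta_1\le\dots\le\delta_{l-1}\le\infty$, be the diagonal entries of the Smith normal form over $\Lambda$ of the matrix $(\gamma(D_bf_j))_{j,\,b\ge2}$. Let $r$ be the number of indices $i$ with $\delta_i<\alpha-e$. Then
$$\dim_KM=\delta_1+\dots+\delta_r+(l-1-r)(\alpha-e).$$
Moreover, $\delta_1+\dots+\delta_r=\ord_\tau\gamma(h)$ for some $r\times r$ minor $h$ of $(D_bf_j)_{j,\,b\ge2}$, where $h=1$ if $r=0$.

Up to sign, $h\,dz_1\wedge\dots\wedge dz_l=dg_1\wedge\dots\wedge dg_l$, where $r$ of the $g_i$ are among the $f_j$, and the other $l-r$ are among the $z_b-z_b(x)$. If $g_i=u^{n_i}g_i'$ with $g_i'$ regular at the generic point of $E$, then $dg_i=u^{n_i}(n_ig_i'\,du/u+dg_i')$. The factor $du/u$ occurs at most once in each term of the wedge product. Hence $dg_1\wedge\dots\wedge dg_l$ vanishes along $E$ to order at least $\sum n_i-1$, and
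$$\ord_E(h)+\kappa\ge r\alpha+(l-r)e-1 .$$
Therefore
\begin{align*}
\alpha+\dim_KM&\ge\alpha+r\alpha+(l-r)e-\kappa-1+(l-1-r)(\alpha-e)\\
&=l\alpha-\kappa-1+e,
\end{align*}
which is at least $(s+1)e$ by (\ref{eq.valuation}).
\end{proof}

\begin{proposition}\label{prop.local}
There is a surjection of $A$-modules $A^m\to Q$, with $Q$ of finite length, such that
\begin{enumerate}
\item $\partial f$ maps to zero in $Q$ for every $\partial\in\Der_k(K)$, and
\item $\dim_KQ\ge c+(c+1)s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep the notation of Lemma \ref{lem.arc}. Let
$$B=(\Lambda/\tau^\alpha\Lambda)\oplus M$$
be the $\Lambda$-algebra in which $M$ is an ideal of square zero. Thus $\dim_KB\ge(s+1)e$. By the Leibniz rule,
$$\theta:A\to B,\qquad\theta(g)=\big(\gamma(g),\ [\gamma(D_2g),\dots,\gamma(D_lg)]\big),$$
is a homomorphism of $K$-algebras; the brackets denote the class in $M$. We apply $\theta$ to vectors entry by entry. Put $v_b=\theta(D_bf)\in B^m$ for $1\le b\le l$, and consider the following $\Lambda$-submodules of $B^m$:
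\begin{gather*}
H=\{(\psi(w_1),\dots,\psi(w_m))\mid\psi\in\Hom_\Lambda(W,M)\}\subseteq M^m,\\
N'=H+\Lambda v_2+\dots+\Lambda v_l,\qquad N=N'+\Lambda v_1 .
\end{gather*}
The module $Q$ will be the image of $A^m$ in $B^m/N$.

\smallskip
\noindent{\it Step 1.} Let $\Delta$ be a derivation of $\Lambda$ that preserves every ideal $\tau^i\Lambda$ and restricts to $\partial\in\Der_k(K)$ on $K$. We claim that
\begin{equation}\label{eq.key}
\theta(\partial f)+\sum_{b=1}^l\Delta(\gamma z_b)\,v_b\in H .
\end{equation}
Consider the $j$-th entry of this vector. By (\ref{eq.chain}) for $g=f_j$, its first component is the class of $\Delta(\gamma f_j)$. This class is zero because $\gamma(f_j)\in\tau^\alpha\Lambda$. Now $\Delta$ acts coordinatewise on $G$, and the $D_i$ commute with each other and with $\partial$. So (\ref{eq.chain}) for $g=D_2f_j,\dots,D_lf_j$ shows that the second component is $[\Delta w_j]$. Finally, the map $\psi:W\to M$, $w\mapsto[\Delta w]$, is $\Lambda$-linear, since $\Delta(\lambda w)-\lambda\Delta w=(\Delta\lambda)w$ lies in $W$. This proves (\ref{eq.key}).

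Given $\partial\in\Der_k(K)$, let $\Delta$ act on power series by applying $\partial$ to each coefficient. Then (\ref{eq.key}) gives
\begin{equation}\label{eq.killed}
\theta(\partial f)\in N .
\end{equation}

Next take $\Delta=\tau\,d/d\tau$, so that $\partial=0$. By Lemma \ref{lem.arc}(1), $\Delta(\gamma z_1)=e\tau^e$, and for $b\ge2$ we can write $\Delta(\gamma z_b)=\tau^e\eta_b$ with $\eta_b\in\Lambda$. Now (\ref{eq.key}) says that $\tau^e(ev_1+\sum_{b\ge2}\eta_bv_b)\in H$. Hence
\begin{equation}\label{eq.euler1}
\tau^ev_1\in N' .
\end{equation}
Taking first components and dividing by $\tau^e$, we also get
\begin{equation}\label{eq.euler2}
e\,\gamma(D_1f)+\sum_{b\ge2}\eta_b\,\gamma(D_bf)\equiv0\pmod{\tau^{\alpha-e}} .
\end{equation}

\smallskip
\noindent{\it Step 2.} We show that $N$ is a $B$-submodule of $B^m$. Since $MH=0$, it is enough to check that $\nu v_b\in H$ for all $\nu\in M$ and all $b$. The entries of $\nu v_b$ are the elements $\gamma(D_bf_j)\nu$ of $M$. For $b\ge2$, this is the element of $H$ given by the map $\psi$ that multiplies $\nu$ by the coordinate of $w$ with index $b$. That map is well defined because $\tau^{\alpha-e}M=0$. For the same reason, (\ref{eq.euler2}) expresses $\nu v_1$ as a $\Lambda$-linear combination of $\nu v_2,\dots,\nu v_l$.

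It follows that $B^m/N$ is an $A$-module via $\theta$, and that the image $Q$ of $A^m\to B^m/N$ is a quotient $A$-module of $A^m$ of finite length. It satisfies (1) by (\ref{eq.killed}).

\smallskip
\noindent{\it Step 3.} We estimate dimensions. As $\Lambda$ is a principal ideal domain, the submodule $W\subseteq G$ is generated by $l-1$ elements, so $\dim_KH\le(l-1)\dim_KM$. Each $v_b$ is killed by $\tau^\alpha$. Hence
$$\dim_KN'\le(l-1)(\dim_KM+\alpha)=(l-1)\dim_KB .$$
By (\ref{eq.euler1}), $\dim_KN/N'\le e$. Since $m-(l-1)=c+1$, we obtain
\begin{equation}\label{eq.count}
\dim_KB^m/N\ge(c+1)\dim_KB-e\ge e\big(c+(c+1)s\big).
\end{equation}

The elements $\theta(1),\theta(z_2),\dots,\theta(z_l)$ generate $B$ as a $\Lambda$-module, so $Q$ generates $B^m/N$ as a $\Lambda$-module. Also, $\theta(z_1-z_1(x))=(\tau^e,0)$, so $\tau^eQ\subseteq Q$. Thus
$$B^m/N=Q+\tau Q+\dots+\tau^{e-1}Q,$$
and $\dim_KB^m/N\le e\dim_KQ$. Comparing with (\ref{eq.count}) gives (2).
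\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Fibers of general projections}\label{sec.fiber}

In this section we add up the local estimates over the points of a fiber. As in the introduction, $s_x$ denotes the socle degree of the local ring $\cO_{Z,x}$ of a finite scheme $Z$. A property holds for {\it general} sections if it holds on a nonempty Zariski open subset of the space of all choices.

\begin{theorem}\label{thm.fiber}
Let $Y$ be a smooth projective scheme of pure dimension $l\ge1$ over a field $k$ of characteristic zero. Let $\cL$ be a line bundle on $Y$, and let $V\subseteq H^0(Y,\cL)$ be a subspace defining a closed embedding. Let $c\ge1$ and $m=l+c$. Then general sections $F_0,\dots,F_m\in V$ define a finite morphism $\phi:Y\to\PP^m$, and every geometric fiber $Z$ of $\phi$ satisfies
\begin{equation}\label{eq.fiber}
\sum_{x\in Z}\big(c+(c+1)s_x\big)\le l+c .
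\end{equation}
\end{theorem}

\begin{proof}
Let $\{G_a\}$ be a basis of $V$ and write $F_j=\sum_a\xi_{ja}G_a$. The $\xi_{ja}$ are coordinates on the affine space $V^{m+1}$. Since $m\ge l$, the tuples with no common zero on $Y$ form a nonempty open subset $U$. For these tuples $\phi$ is finite, because $\cL$ is ample.

We first reduce to the generic point of $U$. A fiber violates (\ref{eq.fiber}) if and only if, for some $r\le m+1$ and some integers $0\le\sigma_1,\dots,\sigma_r\le m$ with $\sum_i(c+(c+1)\sigma_i)>m$, it contains distinct points $x_1,\dots,x_r$ with $s_{x_i}\ge\sigma_i$. There are finitely many choices of $r$ and the $\sigma_i$. For each choice, these conditions define a constructible subset of $U\times Y^r$. Indeed, $s_x\ge\sigma$ means that the quotients of $\cO_{Z,x}$ by the powers $\sigma$ and $\sigma+1$ of its maximal ideal have different lengths, and these lengths are fiber dimensions of coherent sheaves on $U\times Y$. By Chevalley's theorem, the set of points of $U$ for which (\ref{eq.fiber}) fails is constructible. It is therefore enough to show that this set does not contain the generic point.

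So regard the $\xi_{ja}$ as indeterminates, let $K$ be an algebraic closure of the field they generate over $k$, and let $Z\subseteq Y_K$ be the fiber over a point of $\PP^m(K)$. After renumbering the $F_j$, this point is $[1:y_1:\dots:y_m]$. Put $y=(y_1,\dots,y_m)\in K^m$. Since $V$ defines an embedding, the open subset $\{F_0\ne0\}$ of $Y_K$ is affine, and its coordinate ring $T$ is generated over $K$ by the functions $u_a=G_a/F_0$. The ideal of $Z$ in $T$ is generated by the entries of
$$f=(f_1,\dots,f_m)\in T^m,\qquad f_j=\sum_a\xi_{ja}u_a-y_j .$$

For each $x\in Z$, let $Q_x$ be the module that Proposition \ref{prop.local} attaches to $f$ at $x$, and let $Q=\bigoplus_{x\in Z}Q_x$. The $Q_x$ have finite length and are supported at distinct points, so the natural map $T^m\to Q$ is surjective.

As the characteristic is zero, $\partial/\partial\xi_{ja}$ extends to a derivation $\partial_{ja}\in\Der_k(K)$. For $j\ge1$ it kills the coefficients of $F_0$, and hence all the functions $u_b$. Writing $\be_1,\dots,\be_m$ for the standard basis of $T^m$, we find
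$$\partial_{ja}f=u_a\be_j-\partial_{ja}y,\qquad\text{where }\partial_{ja}y\in K^m .$$
By Proposition \ref{prop.local}(1), this vector maps to zero in every $Q_x$, and so in $Q$. Thus the $K$-span of the images of $\be_1,\dots,\be_m$ in $Q$ is stable under multiplication by each $u_a$. It is then a $T$-submodule containing a set of generators, so it equals $Q$. Hence $\dim_KQ\le m$, and (\ref{eq.fiber}) follows from Proposition \ref{prop.local}(2).
\end{proof}

The last paragraph of this proof is the argument of \cite[Section 3]{BE} and \cite[Section 3]{BE2}, with derivations of $K$ taking the place of generic smoothness. To pass from socle degrees to regularity we use a standard interpolation lemma.

\begin{lemma}\label{lem.interpolation}
Let $Z\subseteq\PP^n$ be a nonempty finite scheme over an algebraically closed field. Then $H^0(\cO_{\PP^n}(j))\to H^0(\cO_Z(j))$ is surjective for all $j\ge\sum_{x\in Z}(s_x+1)-1$.
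\end{lemma}

\begin{proof}
For each $x\in Z$, choose a linear form $L_x$ vanishing at $x$ and at no other point of $Z$. The form $P_x=\prod_{x'\ne x}L_{x'}^{s_{x'}+1}$ is invertible at $x$ and is zero in $\cO_{Z,x'}$ for all $x'\ne x$. Since $j-\deg P_x\ge s_x$, the forms of degree $j-\deg P_x$ map onto $\cO_{Z,x}$. Multiplying them by $P_x$ gives the whole summand of $H^0(\cO_Z(j))$ supported at $x$.
\end{proof}

\begin{corollary}\label{cor.fiber}
Let $Z$ be a nonempty geometric fiber as in Theorem \ref{thm.fiber}, and let $\epsilon=\lfloor l/c\rfloor$. For every closed embedding $Z\subseteq\PP^n$, the forms of degree $\epsilon$ map onto $H^0(\cO_Z(\epsilon))$. Equivalently, $\reg(\cI_Z)\le\epsilon+1$.
\end{corollary}

\begin{proof}
By (\ref{eq.fiber}), $c\sum_x(s_x+1)\le l+c$. Hence $\sum_x(s_x+1)\le\epsilon+1$, and Lemma \ref{lem.interpolation} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

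\section{Regularity of powers of ideals and of smooth varieties}\label{sec.powers}

We now prove the remaining results stated in the introduction. For a finitely generated graded $R$-module $M$, let $a^i(M)$ be the top degree of $H^i_\m(M)$, or $-\infty$ if this module is zero. Then $a^*(M)=\max_i a^i(M)$ and $\reg(M)=\max_i\{a^i(M)+i\}$.

\begin{theorem}\label{thm.main}
Let $R$ be a standard graded domain over a field of characteristic zero such that $X=\proj R\subseteq\PP^n$ is smooth of dimension $l\ge1$. Let $J\ne0$ be a homogeneous ideal, possibly $R$ itself, generated in degrees less than $d$, and such that $\proj R/J$ is smooth or empty. Let $c\ge1$ and $\epsilon=\lfloor l/c\rfloor$, and let $I$ be generated by $l+1+c$ general elements of $J_d$. Then for $q\gg0$,
$$a^*(I^q)\le qd+\epsilon-1,\qquad\reg(I^q)\le qd+\epsilon,$$
and $[I^q]_j=[J^q]_j$ for all $j\ge qd+\epsilon$.
\end{theorem}

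\begin{proof}
Write $I=(F_0,\dots,F_m)$ with $m=l+c$, and let $\cI\subseteq\cJ$ be the ideal sheaves of $I$ and $J$ on $X$. Let $\pi:\bx\to X$ be the blowup of $\cJ$. Its center is smooth, so $\bx$ is smooth of dimension $l$. Put $\cL=\cJ\cO_{\bx}\otimes\pi^*\cO_X(d)$. Since $J_{d-1}$ generates $\cJ(d-1)$, it gives a closed embedding $\bx\subseteq X\times\PP(J_{d-1})$. As $J_d=R_1J_{d-1}$, composing with the Segre embedding shows that $J_d\subseteq H^0(\bx,\cL)$ defines a closed embedding of $\bx$. Thus Theorem \ref{thm.fiber} applies to $Y=\bx$ and $V=J_d$. In particular, the $F_i$ define a finite morphism $\phi:\bx\to\PP^m$ with $\phi^*\cO(1)=\cL$.

We claim that $\cI=\cJ$. Away from the center this holds because the $F_i$ have no common zero on $\bx$. Over a geometric point $x$ of the center, the fiber of $\pi$ is the projective space whose space of linear forms is the fiber of $\cJ(d)$ at $x$. The $F_i$ restrict to linear forms with no common zero, so they span that space. The claim follows from Nakayama's lemma.

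Consequently $\bx$ is also the blowup of $\cI$, and $(\pi,\phi)$ embeds it in $X\times\PP^m$. So $\pi$ embeds each fiber of $\phi$ in $\PP^n$. Since $\phi$ is finite, $\phi_*$ commutes with base change. By Corollary \ref{cor.fiber} and Nakayama's lemma, the natural map
\begin{equation}\label{eq.surjection}
R_\epsilon\otimes_k\cO_{\PP^m}\longrightarrow\phi_*\pi^*\cO_X(\epsilon)
\end{equation}
is therefore surjective.

For $q\gg0$ we have $\pi_*\cL^q=\cI^q(qd)$ and $R^i\pi_*\cL^q=0$ for $i>0$. Hence
$$H^i(X,\cI^q(qd+j))=H^i(\bx,\cL^q\otimes\pi^*\cO_X(j))\qquad\text{for all $i$ and $j$}.$$
Twist (\ref{eq.surjection}) by $\cO(q)$, with $q\gg0$, and take global sections. We find that $H^0(X,\cI^q(qd+\epsilon))$ is spanned by products of $q$ of the $F_i$ with elements of $R_\epsilon$. In other words, $[H^1_\m(I^q)]_{qd+\epsilon}=0$. Since $\cL$ is ample, Serre vanishing gives, for $1\le i\le l$ and $q\gg0$,
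$$[H^{i+1}_\m(I^q)]_{qd+\epsilon-i}=H^i(\bx,\cL^q\otimes\pi^*\cO_X(\epsilon-i))=0 .$$
The higher local cohomology modules vanish for dimension reasons, and $H^0_\m(I^q)=0$ because $R$ is a domain.

By the Castelnuovo--Mumford lemma \cite[Theorem 4.3]{Ei}, a module $M$ with $H^0_\m(M)=0$ and $[H^i_\m(M)]_{r-i+1}=0$ for all $i\ge1$ has regularity at most $r$. Thus $\reg(I^q)\le qd+\epsilon$. As $H^0_\m(I^q)=0$, we also get $a^*(I^q)\le\reg(I^q)-1\le qd+\epsilon-1$. Finally, for $j\ge qd+\epsilon$,
$$[I^q]_j\subseteq[J^q]_j\subseteq H^0(X,\cI^q(j))=[I^q]_j .\qedhere$$
\end{proof}

\begin{remark}
If $c$ divides $l$, the bounds of Theorem \ref{thm.main} can be attained for $q\gg0$ only if some fiber of $\phi$ consists of $\epsilon+1$ distinct points on a line in $\PP^n$. Indeed, by (\ref{eq.fiber}), a fiber with $\sum_x(s_x+1)=\epsilon+1$ is then reduced, and $\epsilon+1$ points not on a line impose independent conditions on forms of degree $\epsilon-1$. So if there is no collinear fiber of this kind, the proof goes through with $\epsilon-1$ in place of $\epsilon$.
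\end{remark}

Both parts of Theorem \ref{intro.sharp} come from projecting a complete intersection from a point. Let
$$R=k[x_0,\dots,x_{l+c+1}]/(G_0,\dots,G_c),$$
where the $G_i$ are forms of the same degree $\delta$ defining a smooth complete intersection $X$ of dimension $l\ge1$. Then $R$ is a normal domain with at most an isolated singularity. An ideal $I$ generated by $l+1+c$ general linear forms is the image in $R$ of the ideal of a point $P\notin X$. Replacing the $G_i$ by linear combinations, we may assume that $G_0(P)\ne0$ and $G_1(P)=\dots=G_c(P)=0$. The lines through $P$ are parametrized by the points $v$ of a hyperplane $\PP^{l+c}$ not containing $P$, and
\begin{equation}\label{eq.expand}
G_i(\lambda P+\mu v)=\sum_{j=1}^{\delta}G_{ij}(v)\,\lambda^{\delta-j}\mu^j\qquad(1\le i\le c),
\end{equation}
where $G_{ij}$ is a form of degree $j$.

\begin{lemma}\label{lem.line}
If at most $l+c$ of the forms $G_{ij}$ are nonzero, then for every $q\ge1$ we have $\m^{q+\delta-2}\not\subseteq I^q$, $a^*(I^q)\ge q+\delta-2$ and $\reg(I^q)\ge q+\delta-1$.
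\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. The $G_{ij}$ then have a common zero $v\in\PP^{l+c}$. Restriction to the line joining $P$ and $v$ maps $R/I^q$ onto $k[\lambda,\mu]/(G_0(\lambda P+\mu v),\mu^q)$. Since $G_0(P)\ne0$, this ring is a complete intersection of type $(\delta,q)$, and it is nonzero in degree $q+\delta-2$. The assertions follow because $R/I^q=H^0_\m(R/I^q)$ embeds in $H^1_\m(I^q)$.
\end{proof}

\begin{example}\label{ex.sharp}
Let $\operatorname{char}k=0$, and take any smooth complete intersection as above with $\delta=\lfloor l/c\rfloor+1$. There are $c\delta\le l+c$ forms $G_{ij}$. By Lemma \ref{lem.line} and Theorem \ref{thm.main},
$$a^*(I^q)=q+\lfloor l/c\rfloor-1\quad\text{and}\quad\reg(I^q)=q+\lfloor l/c\rfloor\qquad\text{for } q\gg0 .$$
For $c=1$, the existence of the multisecant lines used here was observed by Lazarsfeld (see \cite{BE}).
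\end{example}

\begin{example}\label{ex.charp}
Let $k$ be infinite of characteristic $p>0$, let $l\ge2c$, and let $\delta=p^a+1$ with $a\ge1$. Choose distinct nonzero elements $\beta_0,\dots,\beta_{l+c+1}\in k$, and let $X$ be defined by the forms
$$\sum_{j=0}^{l+c+1}\beta_j^{\,i}x_j^\delta,\qquad0\le i\le c .$$
Any $c+1$ columns of the matrix $(\beta_j^{\,i})$ are linearly independent. Hence each point of $X$ has at least $c+2$ nonzero coordinates, and the Jacobian matrix $(\beta_j^{\,i}x_j^{\delta-1})$ has rank $c+1$ there. So $X$ is a smooth complete intersection of dimension $l$.

The only monomials in $\lambda,\mu$ that occur in $(\lambda P_j+\mu v_j)^{p^a+1}$ are $\lambda^\delta$, $\lambda^{\delta-1}\mu$, $\lambda\mu^{\delta-1}$ and $\mu^\delta$. This is the familiar reason why such Fermat equations admit many lines (cf.\ \cite{Cheng}). It shows that at most $3c\le l+c$ of the forms $G_{ij}$ in (\ref{eq.expand}) are nonzero. By Lemma \ref{lem.line},
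$$\m^{q+p^a-1}\not\subseteq I^q\quad\text{and}\quad\reg(I^q)\ge q+p^a\qquad\text{for all } q\ge1 .$$
Since $a$ is arbitrary, Theorem \ref{intro.sharp}(2) follows. For $l=2$ and $c=1$, these counterexamples are smooth surfaces in $\PP^4$.
\end{example}

We close with the application to smooth varieties. The vector bundle argument below is that of Lazarsfeld \cite{La}, as extended by Kwak \cite{Kw}; Corollary \ref{cor.fiber} supplies the surjection from which it starts. It also makes the case $c=1$ of Conjecture \ref{conj} effective.

\begin{theorem}\label{thm.EG}
Let $X\subsetneq\PP^n$ be a smooth irreducible nondegenerate variety of dimension $l\ge1$ over an algebraically closed field $k$ of characteristic zero, with homogeneous coordinate ring $R$. Set
$$\rho=\deg X-\codim X+1+\sum_{j=3}^l(j-2)\binom{l+j-1}{j}.$$
Then $\reg(\cI_X)\le\rho$. If $I\subseteq R$ is generated by $l+2$ general linear forms, then $\m^{q+l}\subseteq I^q$ for all $q\ge\max\{1,\rho-l-1\}$.
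\end{theorem}

\begin{proof}
Let $L_0,\dots,L_n$ be a general basis of $R_1$. Let $I=(L_0,\dots,L_{l+1})$, and let $\phi:X\to\PP^{l+1}$ be the corresponding projection. For $n'=\min\{n,2l+1\}$, the forms $L_0,\dots,L_{n'}$ embed $X$ in $\PP^{n'}$. Put
$$V_0=k,\qquad V_1=\langle L_{l+2},\dots,L_n\rangle,\qquad V_j=\Sym^j\langle L_{l+2},\dots,L_{n'}\rangle\quad(2\le j\le l).$$
Then $\dim V_1=\codim X-1$, and $\dim V_j\le\binom{l+j-1}{j}$ for $j\ge2$.

By Corollary \ref{cor.fiber}, the forms of degree $l$ in $L_0,\dots,L_{n'}$ map onto $H^0(\cO_Z(l))$ for each fiber $Z$ of $\phi$. On $Z$, the forms $L_0,\dots,L_{l+1}$ are scalar multiples of a single one, which vanishes nowhere. By Nakayama's lemma we obtain an exact sequence
$$0\longrightarrow\cE\longrightarrow\cF=\bigoplus_{j=0}^lV_j\otimes\cO_{\PP^{l+1}}(-j)\longrightarrow\phi_*\cO_X\longrightarrow0 .$$
Since $\phi_*\cO_X$ is Cohen--Macaulay of codimension one, $\cE$ is locally free. Its rank is $r=\sum_j\dim V_j$, and its determinant has degree $-\deg X-\sum_jj\dim V_j$.

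We have $H^i(\cE(1-i))=0$ for $0\le i\le l$. For $i=0$ this holds because $X$ is nondegenerate, and for $i=1$ because $H^0(\cO_X)=k$. For $2\le i\le l$ it follows from the Kodaira vanishing $H^{i-1}(\cO_X(1-i))=0$. By Serre duality, $\cE^\vee$ is $(-2)$-regular. In characteristic zero, the $j$-th exterior power of an $a$-regular vector bundle on projective space is $ja$-regular \cite[Corollary 1.8.10]{PAG}. Since $\cE\simeq\bigwedge^{r-1}\cE^\vee\otimes\det\cE$, we get
\begin{align*}
\reg(\cE)&\le-2(r-1)+\deg X+\sum_{j=0}^lj\dim V_j\\
&=\deg X-\dim V_1+\sum_{j=3}^l(j-2)\dim V_j\ \le\ \rho .
\end{align*}

For $j\ge\rho-1$ we thus have $H^1(\cE(j))=0$, so $H^0(\cF(j))\to H^0(\cO_X(j))$ is surjective. Its image lies in $R_j$, and in $I^{j-l}$ when $j>l$. This proves the second assertion, and it shows that $H^1(\cI_X(\rho-1))=0$. For $1\le i\le l$, the group $H^i(\cO_X(\rho-1-i))$ embeds in $H^{i+1}(\cE(\rho-1-i))=0$. Hence $H^{i+1}(\cI_X(\rho-1-i))=0$ for all $i\ge1$, and $\cI_X$ is $\rho$-regular.
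\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
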